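# Any metallic phase between three-dimensional topological and trivial insulators is exponentially thin at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transition between a strong topological insulator and a $\mathbb Z_2$-trivial insulator on the cubic lattice with Gaussian potential disorder of strength $W$. We prove that the set of masses at which the band center is not localized is nonempty and has diameter at most $\exp[-(S-o(1))/W^2]$. Here $S$ is the least action of a potential that binds a zero mode of the clean Dirac semimetal. Outside this window the system is an Anderson insulator, with opposite $\mathbb Z_2$ indices on the two sides. Its localization length follows the Dirac law $1/|m-m_c|$ up to subexponential factors. Inside the window the localization length is at least $\exp[(S-o(1))/W^2]$.

## I. Introduction

In a clean crystal with inversion symmetry, a three-dimensional topological insulator becomes trivial by passing through a Dirac semimetal. Weak short-ranged disorder is perturbatively irrelevant at this point. Perturbation theory therefore predicts a direct transition at a shifted mass, and early simulations agreed [1–3].

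Rare regions complicate this picture. They bind power-law resonances at the Dirac node and give it a density of states of order $e^{-\mathrm{const}/W^2}$ [4]. Wilson recently computed the instanton action and fluctuation prefactor for a Weyl cone [5], and the subject is reviewed in Ref. [6]. Fu, Wilson, Huse and Pixley [7] gave numerical evidence that these resonances open the critical line into a diffusive metal. Their data show a sliver that narrows at weak disorder, but they give no law for its width.

The rigorous results we know of do not resolve this scale. Aizenman's weak-disorder method [8] proves localization at a distance from a clean band edge that is a power of $W$. For the three-dimensional Anderson model with bounded disorder, Elgart [9] reaches within $W^{4-\epsilon}$ of the renormalized edge. Bal [10] derives topological indices from a Born-approximated operator in two dimensions, without treating localization. Topological arguments force delocalization somewhere between distinct two-dimensional phases [11], but do not say where. The recent proof of extended states in the scalar Anderson model [12] concerns a fixed energy interval rather than a band touching.

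Here we bound the width of the sliver in the model of Ref. [7], with an exponent given by the instanton action. The result is non-perturbative and holds in infinite volume. We do not prove that the width is positive, or that transport inside the window is diffusive.

The paper is organized as follows. Section II defines the model and states the theorem. Section III constructs the critical line for a potential whose rare regions have been clipped. Section IV restores those regions and completes the proof, and Sec. V discusses the consequences. Appendix A collects standard estimates, and Appendix B treats the $\mathbb Z_2$ index.

## II. Model and Approach

On $\ell^2(\mathbb Z^3;\mathbb C^4)$ consider $H=D_m+V$, where

$$D_m(k)=-t\sum_{j=1}^3\alpha_j\sin k_j+\Big[m_0+m_2\sum_{j=1}^3(1-\cos k_j)\Big]\beta,\qquad m_0=m_*+m .$$

Here $\alpha_j=\tau_x\otimes\sigma_j$ and $\beta=\tau_z\otimes\sigma_0$. The $V(x)$ are independent centered Gaussians of variance $W^2$. We fix $t,m_2\neq0$ and tune $m$ in $|m|\le|m_2|$.

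The clean gap closes at $m_*\in\{0,-2m_2,-4m_2,-6m_2\}$, and we fix any one of these values. The strong-to-weak transition quoted in Ref. [7] at mass ratio $-2$ is $m_*=-2m_2$ in this notation. The operator $D=D_0$ has one or three nodes $k_a\in\{0,\pi\}^3$. We write $e_a(x)=e^{ik_a\cdot x}=\pm1$.

Define the instanton action

$$S=\inf\Big\{\tfrac12\|U\|_2^2:\ U\in\ell^2(\mathbb Z^3;\mathbb R),\ (D+U)\psi=0\text{ for some }0\ne\psi\in\ell^2\Big\}.$$

It satisfies

$$\frac1{2I}\le S<\infty,\qquad I=\int\frac{d^3k}{(2\pi)^3}\,\|D(k)^{-1}\|^2 . \tag{1}$$

Indeed, $\psi=-D^{-1}U\psi$ gives $\|\psi\|_\infty\le\sqrt I\,\|U\|_2\|\psi\|_\infty$. For finiteness, choose a finite set $X$ such that $1_XD^{-1}1_X$ has an eigenvalue $b\ne0$, with eigenvector $v$. Then $U=-1_X/b$ binds $\psi=D^{-1}v$.

Let $G(z)=(H-z)^{-1}$. We use $|\cdot|$ for the maximum norm on lattice sites and the operator norm on matrices, and set $\langle x\rangle=1+|x|$. The *localization length* $\xi(m)\in[1,\infty]$ is the least $\xi\ge1$ such that

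$$\sup_{y\neq0}\mathbb E|G(0,x;iy)|^{1/8}\le W^{-1}e^{-|x|/\xi}\quad\text{for all }x .$$

If $\xi<\infty$, the Kubo conductivity $\lim_{y\to0}\pi^{-1}y^2\sum_xx_1^2\,\mathbb E\operatorname{tr}G(0,x;iy)^*G(0,x;iy)$ vanishes, because $|G|\le1/|y|$ [13]. The strong index $\nu\in\mathbb Z_2$ is then defined (Appendix B).

Let $\mathcal M_W$ be the set of masses near which $\xi$ is unbounded. Any metallic phase at the band center lies in $\mathcal M_W$.

**Theorem.** *Fix $\varepsilon\in(0,S)$ and put $\Delta=e^{-(S-\varepsilon)/W^2}$. There are $c,C,W_0>0$ such that for each $0<W<W_0$ there is a mass $m_c$ with the following properties.*

*(i) If $|m-m_c|\ge\Delta$, $|E|\le c|m-m_c|$ and $y\ne0$, then*

$$\mathbb E|G(0,x;E+iy)|^{1/8}\le e^{5S/W^2}e^{-c|m-m_c||x|}.$$

*Moreover $\xi(m)\le C/(W^2|m-m_c|)$.*

*(ii) For every $m$, $\ \xi(m)\ge e^{-\varepsilon/W^2}/(|m-m_c|+\Delta)$.*

*(iii) For $m\ge m_c+\Delta$ and $m\le m_c-\Delta$, the index $\nu$ equals its clean value at $m>0$ and $m<0$, respectively. These values differ, and*

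$$\emptyset\ne\mathcal M_W\subset[m_c-\Delta,\ m_c+\Delta].$$

Letting $\varepsilon\to0$ gives the main conclusion,

$$\operatorname{diam}\mathcal M_W\le e^{-(S-o(1))/W^2}. \tag{2}$$

Parts (i) and (ii) also give a two-sided law. For each $0<a<S$,

$$\operatorname{diam}\{m:\xi(m)\ge e^{a/W^2}\}=e^{-(a+o(1))/W^2}. \tag{3}$$

The proof does not expand the self-energy. We first clip the potential so that no small cube has enough action to bind a zero mode. For the clipped potential, we control the Green function on an exponentially large torus using dressed plane waves. This step adapts the use of correctors and concentration inequalities in stochastic homogenization [14]. We then restore the clipped regions with a self-avoiding expansion of Aizenman–Molchanov type [15].

Throughout, we use the parameters

$$\gamma=\frac{\varepsilon}{200S},\qquad p=\frac3{1+\gamma},\qquad q=\frac3\gamma,\qquad s=1-\gamma .$$

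Primes on exponents denote Hölder conjugates. We will choose a small $\delta$, then a large integer $R=1/\eta$, and finally $W$ small. Let $\mathbb T=\mathbb Z_L^3$, where $L$ is the least multiple of $2R$ above $e^{2S/W^2}$.

Constants may depend on the clean model and on $\varepsilon$. In Sec. III they are independent of $\delta$ and $\eta$ unless marked. They never depend on $W$ or $m$.

## III. The perturbative semimetal line

### A. Clipping the potential

A *cube* is any translate in $\mathbb T$ of $\{1,\dots,R\}^3$. Define the convex set

$$\mathcal C=\Big\{U:\ \tfrac12\sum_{x\in Q}U(x)^2\le S-\varepsilon/4\ \text{ for every cube }Q\Big\}.$$

Let $\tilde V$ be the Euclidean projection of $V$ onto $\mathcal C$. The map $V\mapsto\tilde V$ is odd, is 1-Lipschitz in $\ell^2$, and commutes with lattice symmetries.

The Lagrange conditions give $V-\tilde V=\sum_Q\lambda_Q1_Q\tilde V$, where $\lambda_Q\ge0$ vanishes unless the constraint on $Q$ is saturated. Hence $|\tilde V|\le|V|$. Also $\tilde V=V$ outside the cubes on which $V$ has action at least $S-\varepsilon/4$.

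Let $\chi$ be a smooth radial bump, equal to one near the origin and supported in the unit ball. Put

$$\Pi_a=\chi\big((k-k_a)/\eta\big),\qquad \Pi=\sum_a\Pi_a,\qquad K_m=(1-\Pi)D_m^{-1}.$$

Below, $K$ stands for either $K_m$ with $|m|\le2\eta$ or $D_\eta^{-1}$. With $\omega(x)=(1+\eta|x|)^{-10}$, the kernels obey (Appendix A)

$$|K(x)|\le C\langle x\rangle^{-2}\omega(x),\qquad|\Pi(x)|\le C\eta^3\omega(x),\qquad|(\Pi K)(x)|\le C\eta^2\omega(x). \tag{4}$$

For $U\in\mathcal C$, the Cauchy–Schwarz inequality gives

$$\sum_{x\in Q}|U(x)|\le C\eta^{-3/2},\qquad \omega*|U|\le C\eta^{-3/2}. \tag{5}$$

Fix a tiling of $\mathbb T$ by cubes, and set $[f]=(\sum_Q\max_Q|f|^p)^{1/p}$, summed over the tiles. The next lemma is the only place where the variational definition of $S$ is used.

**Lemma 1.** *For large $R$ and all $U\in\mathcal C$, the operator $1+KU$ is invertible, with*

$$\|(1+KU)^{-1}f\|_\infty\le C\|f\|_\infty,\qquad[(1+KU)^{-1}f]\le C[f].$$

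*Proof.* Let $w=1$ or $w(x)=(1+\eta|x-x_0|)^{-4}$. It suffices to prove

$$\|w\psi\|_\infty\le C\|w(1+KU)\psi\|_\infty .$$

The second bound of the lemma then follows from Young's inequality on the lattice of tiles, since $4>3$.

Suppose this fails along a sequence with $R\to\infty$. Translate and rescale so that $w(0)=|\psi(0)|=\|w\psi\|_\infty=1$. Then $|\psi(x)|\le(1+\eta|x|)^4$, and $(1+KU)\psi\to0$ pointwise.

Along a subsequence, $U$ and $\psi$ converge pointwise, and $K(x)\to D^{-1}(x)$. The limits satisfy $\frac12\|U\|_2^2\le S-\varepsilon/4$ and $\|\psi\|_\infty=1$.

For $r\ge2|x|$, Cauchy–Schwarz on $r<|x'|\le R$ and (5) beyond give

$$\sum_{|x'|>r}|K(x-x')|\,|U(x')|\,(1+\eta|x'|)^4\le C(r^{-1/2}+\eta^{1/2}).$$

We may therefore pass to the limit and obtain $\psi=-D^{-1}U\psi$.

By the Hardy–Littlewood–Sobolev (HLS) inequality, $D^{-1}$ maps $\ell^2\to\ell^6$, $\ell^{3/2}\to\ell^3$ and $\ell^{6/5}\to\ell^2$. Since $U\in\ell^2$, we find successively that $\psi\in\ell^6$, $\ell^3$ and $\ell^2$. This contradicts the definition of $S$. ∎

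### B. The Green function from dressed plane waves

Let $|m|\le\eta$, $\mu\ne0$ and $\delta\le\frac14$. Call $U\in\mathcal C$ *$(m,\mu,\delta)$-regular* if $D_m+U$ is invertible and the $4\times4$ matrix fields

$$\Phi_a=\mu(D_m+U)^{-1}\beta e_a$$

satisfy $\|\Pi\Phi_a-e_a\|_\infty\le\delta$ for all $a$. For $U=0$ and $\mu=m$ one has $\Phi_a=e_a$. Thus $\mu$ plays the role of the renormalized mass.

**Lemma 2.** *For $\delta$ and $\eta$ small enough, the following holds for every $(m,\mu,\delta)$-regular $U$.*

*(a) $\|\Phi_a\|_\infty\le C$ and $|\mu-m|\le\delta|m|+C\eta^{3/2}$.*

*(b) Let $|m'|\le2\eta$, $|y|\le\Delta$ and $\mu'=\mu+m'-m$. Suppose that $\lambda:=|\mu'|+|y|\ge|\mu|\ge1/L$. Then $H'=D_{m'}+U-iy$ has an inverse $G'$, and*

$$\|G'\|_{p\to p}\le C_\eta/\lambda,\qquad\|G'\|_{p\to q}\le C_\eta,\qquad\|\Pi G'\|_{p\to\infty}\le C\eta^\gamma . \tag{6}$$

*Proof.* (a) Applying $K_m$ to $(D_m+U)\Phi_a=\mu\beta e_a$ gives

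$$\Phi_a=\Pi\Phi_a-K_mU\Phi_a .$$

Lemma 1 now bounds $\Phi_a$. For the second claim, multiply the equation for $\Phi_a$ by $e_a$ and average over $\mathbb T$. The average of $e_a\Phi_a$ is within $\delta$ of the identity, and the potential term is $O(\eta^{3/2})$ by (5).

(b) We construct an approximate inverse, treating low and high momenta separately.

*Smallness of the dressing.* Put $\phi_a=\Phi_a-e_a$. By the identity above, $|\phi_a|\le\delta+C\,|K_m|*|U|$. On a cube $Q$, estimate the contribution of neighboring cubes by Young's inequality, with $U\in\ell^2$ and the kernel in $\ell^r$, $1/r=1/2+1/p$. Estimate the rest by (5). This gives

$$\|\phi_a\|_{\ell^p(Q)}\le C\eta^{-3/p}(\delta+\eta^{1/2}).$$

Let $v$ have Fourier support in $|k|\le\eta$. It is reproduced by convolution with a kernel bounded by $C\eta^3\omega$, so $[v]\le C\eta^{3/p}\|v\|_p$. Consequently

$$\|\phi_av\|_p\le C(\delta+\eta^{1/2})\|v\|_p . \tag{7}$$

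*Low momenta.* Given $f$, set $v_a=e_a\Pi_a(D_{\mu'}-iy)^{-1}f$, which has Fourier support in $|k|\le\eta$. By Appendix A,

$$\lambda\|v_a\|_p+\|\nabla v_a\|_p+\|v_a\|_q\le C\|f\|_p,\qquad\|v_a\|_\infty\le C\eta^\gamma\|f\|_p . \tag{8}$$

The definition of $\Phi_a$ gives

$$H'\Phi_a=(\mu'\beta-iy)e_a+\big((\mu'-\mu)\beta-iy\big)\phi_a . \tag{9}$$

Apply the discrete product rule to $H'(\Phi_av_a)$ and to $(D_{\mu'}-iy)(e_av_a)=\Pi_af$, and subtract:

$$\big(H'(\Phi_av_a)-\Pi_af\big)(x)=\big((\mu'-\mu)\beta-iy\big)\phi_a(x)v_a(x)+\sum_{x'}D(x,x')\phi_a(x')\big(v_a(x')-v_a(x)\big).$$

The first coefficient has norm at most $2\lambda$. By (7) and (8), the right side has $\ell^p$ norm at most $C(\delta+\eta^{1/2})\|f\|_p$.

*High momenta.* Set $u=(1+K_{m'}U)^{-1}K_{m'}f$. Then $u=K_{m'}(f-Uu)$, so

$$H'u=(1-\Pi)f+\Pi Uu-iyu .$$

Since $p<3$, the function $\langle x\rangle^{-2}$ is in $\ell^{p'}$. Thus (4) gives $[K_{m'}f]\le C\|f\|_p$, and Lemma 1 gives $[u]\le C\|f\|_p$. By (4) and (5),

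$$\|\Pi Uu\|_p\le C\eta^{3/2-3/p}[u]\le C\eta^{1/2-\gamma}\|f\|_p .$$

Also $|y|\,\|u\|_p\le C\Delta\eta^{-3/p}\|f\|_p$, which is negligible for small $W$.

*Conclusion.* The map $\mathcal Pf=u+\sum_a\Phi_av_a$ satisfies $\|H'\mathcal P-1\|_{p\to p}\le\frac12$ once $\delta$ and $\eta$ are small. Hence $G'=\mathcal P(H'\mathcal P)^{-1}$, and it suffices to check (6) for $\mathcal P$.

The first two bounds follow from (8) and $\|u\|_q\le\|u\|_p\le C_\eta\|f\|_p$. For the third, use the last bound in (8) together with

$$\|\Pi u\|_\infty\le\|\Pi K_{m'}f\|_\infty+\|\Pi K_{m'}Uu\|_\infty\le C(\eta^\gamma+\eta^{1/2})\|f\|_p .\qquad∎$$

We fix $\delta$ from now on. The norm bounds imply pointwise decay.

**Lemma 3.** *In the setting of Lemma 2(b), let $|z-iy|\le c_\eta\lambda$ and $\tilde G=(D_{m'}+U-z)^{-1}$. Then $|\tilde G(x,x')|\le C_\eta$, and*

$$|\tilde G(x,x')|\le g(x-x'),\qquad g(x):=C_\eta L^{5\gamma}\langle x\rangle^{-2}e^{-c_\eta\lambda|x|}. \tag{10}$$

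*Proof.* By a Neumann series, $\tilde G$ and $\tilde G^*$ satisfy the first two bounds in (6). This gives the uniform bound on the entries. Duality and Riesz–Thorin interpolation give

$$\|\tilde G\|_{2\to2}\le C_\eta/\lambda,\qquad\|\tilde G\|_{q'\to p'}+\|\tilde G\|_{3/2\to3}\le C_\eta .$$

Each row and column of $\tilde G$ therefore has $\ell^{p'}$ norm, and hence $\ell^2$ norm, at most $C_\eta$. By Hölder's inequality its $\ell^{3/2}$ norm is at most $C_\eta L^\gamma$.

Let $w$ be the distance to $x'$. The commutators $J=[w,D]$ and $J_2=[w,J]$ are bounded nearest-neighbor operators, and

$$|x-x'|^2\,\tilde G(x,x')=\big(2\tilde GJ\tilde GJ\tilde G-\tilde GJ_2\tilde G\big)(x,x').$$

The right side is at most $C_\eta L^{2\gamma}$, so $|\tilde G(x,x')|\le C_\eta L^{2\gamma}\langle x-x'\rangle^{-2}$.

Conjugation by $e^{c_\eta\lambda w}$ gives the Combes–Thomas bound $|\tilde G(x,x')|\le C_\eta Le^{-c_\eta\lambda|x-x'|}$. Take the geometric mean of the two bounds with weights $1-\gamma$ and $\gamma$, and use $\langle x\rangle^{2\gamma}\le L^{2\gamma}$. ∎

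### C. Tuning the mass

Let $\mathcal G(m,\mu,\delta)$ be the event that $\tilde V$ is $(m,\mu,\delta)$-regular, and put $\mu_*=e^{-S/W^2}$.

**Proposition 4.** *Fix $\eta$ small enough. For all small $W$ there are deterministic $|\bar m|\le\eta$ and $\bar\mu\in[\mu_*/2,\mu_*)$ such that*

$$\mathbb P\big(\mathcal G(\bar m,\bar\mu,\delta)\big)\ge1-L^{-100}.$$

*Proof.* We lower $m$ in small steps, retuning $\mu$ at each step.

*Starting point.* For $m=\mu=\eta$, we have $\Phi_a=(1+D_\eta^{-1}\tilde V)^{-1}e_a$. Lemma 1, (4) and (5) give

$$\|\Pi\Phi_a-e_a\|_\infty=\|\Pi D_\eta^{-1}\tilde V\Phi_a\|_\infty\le C\eta^{1/2}.$$

Thus $\mathcal G(\eta,\eta,\delta/2)$ always holds.

*Changing the mass.* Let $\mu\ge\mu_*$. On $\mathcal G(m,\mu,\delta/2)$, (6) bounds the inverse of $D_m+\tilde V$ on $\ell^\infty$ by $C_\eta L^{3/p}/\mu\le L^3$. Changing $m$ by at most $L^{-4}$ therefore changes $\Phi_a$ by $O(1/L)$. Hence

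$$\mathcal G(m,\mu,\delta/2)\subset\mathcal G(m',\mu,\delta)\quad\text{for }|m'-m|\le L^{-4},\ |m'|\le\eta. \tag{11}$$

*The conditional mean.* Suppose that $\mathcal G=\mathcal G(m,\mu,\delta)$ has probability at least $\frac12$, with $\mu\ge\mu_*$. This event is invariant under translations, inversion, cyclic permutation of the axes, and $V\to-V$. The last invariance follows because $\Gamma=\tau_y\otimes\sigma_0$ anticommutes with $D_m$.

The operator $\bar G=\mathbb E[(D_m+\tilde V)^{-1}\mid\mathcal G]$ is therefore translation invariant. Its symbol at $k_a$ is a Hermitian matrix, constrained as follows.

- Inversion makes it commute with $\beta$.
- Time reversal makes each of its two $2\times2$ blocks scalar.
- The symmetry $V\to-V$ makes it anticommute with $\Gamma$.

It is thus a real multiple of $\beta$. Cyclic symmetry makes the multiple independent of $a$. We conclude that

$$\mathbb E[\Pi\Phi_a\mid\mathcal G]=\theta e_a,\qquad\theta\in\mathbb R,\quad|\theta-1|\le\delta .$$

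*Fluctuations.* For any two configurations $V_1,V_2\in\mathcal G$, the resolvent identity gives

$$\Pi(\Phi_{a,1}-\Phi_{a,2})=\Pi(D_m+\tilde V_1)^{-1}(\tilde V_2-\tilde V_1)\Phi_{a,2}.$$

By (6) and $p\ge2$, this is at most $C\eta^\gamma\|V_1-V_2\|_2$ at every site.

Extend the real and imaginary parts of each entry of $\Pi\Phi_a(x)$ from $\mathcal G$ to all potentials, keeping this Lipschitz constant. Each extension has standard deviation at most $C\eta^\gamma W$, so its mean differs from its conditional mean by $O(W)$.

Gaussian concentration [16] and a union bound now give $\|\Pi\Phi_a-\theta e_a\|_\infty\le\delta/4$ on $\mathcal G$ for all $a$, except with probability

$$CL^3\exp(-c\,\delta^2\eta^{-2\gamma}/W^2)\le L^{-104}.$$

The last inequality fixes $\eta$. Replacing $\mu$ by $\mu/\theta$ divides $\Phi_a$ by $\theta$, so

$$\mathbb P\big(\mathcal G(m,\mu/\theta,\delta/2)\big)\ge\mathbb P\big(\mathcal G(m,\mu,\delta)\big)-L^{-104}. \tag{12}$$

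*Iteration.* Alternate (11) and (12), moving $m$ from $\eta$ toward $-\eta$ in at most $L^4$ steps. Stop the first time that $\mu<\mu_*$. At every step $\mu$ stays positive and changes by a factor less than two.

The procedure must stop, because Lemma 2(a) forces $\mu<0$ at $m=-\eta$. The total loss of probability is at most $L^{-100}$. ∎

We define

$$m_c=\bar m-\bar\mu .$$

On $\mathcal G(\bar m,\bar\mu,\delta)$, Lemma 3 applies to every $|m|\le2\eta$ and $|y|\le\Delta$ for which $\lambda=|m-m_c|+|y|\ge\Delta$. From here on, constants may depend on $\delta$ and $\eta$.

## IV. Anderson localization transitions

### A. Restoring the rare regions

The clipped potential depends on the values inside the rare regions. To average over those values without changing the background, we resample a small part of the disorder.

Write $V=V^0+W^2\zeta$, where $V^0$ has variance $W^2-W^4$ and $\zeta$ is an independent standard Gaussian field. Call a cube *rare* if $\frac12\sum_Q(V^0)^2\ge S-\varepsilon/2$. Since $R$ is fixed, this has probability

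$$n\le e^{-(S-\varepsilon/2-o(1))/W^2}.$$

Join overlapping rare cubes into *clusters*, and let $B$ be their union. With $\zeta'$ an independent copy of $\zeta$, put

$$V'=V^0+W^2(\zeta1_{B^c}+\zeta'1_B).$$

Conditioning on $V^0$ shows that $V'$ has exactly the law of $V$. Let $G_{\mathbb T}=(D_m+V'-z)^{-1}$ and $\tilde G=(D_m+\tilde V-z)^{-1}$.

Let $\mathcal A$ be the translation-invariant event on which:

- $\mathcal G(\bar m,\bar\mu,\delta)$ holds;
- $\|W^2\zeta\|_\infty\le W^{1/2}$ and $\|V^0\|_\infty\le C$;
- every cluster has diameter at most $C$.

For large $C$ we have $\mathbb P(\mathcal A^c)\le2L^{-100}$. The second condition follows from Gaussian tails. For the third, a sufficiently long cluster contains $N$ disjoint rare cubes within a bounded distance. This has probability at most $C_NL^3n^N$, and $n\le L^{-1/6}$.

On $\mathcal A$, every cube where $V$ has action at least $S-\varepsilon/4$ is rare. Hence $\tilde V=V=V'$ off $B$, and

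$$U:=V'-\tilde V=(u+W^2\zeta')1_B,$$

where $u$ is bounded and depends only on $(V^0,\zeta)$. The background $\tilde G$ and the event $\mathcal A$ are independent of $\zeta'$.

For a family $\mathcal F$ of clusters, let $G_{\mathcal F}$ be the resolvent with $U$ switched on only in those clusters. Write $U_X=U1_X$. Two resolvent identities give

$$G_{\mathcal F}=\tilde G-\sum_{X\in\mathcal F}\tilde G\,T_{X,\mathcal F}\,G_{\mathcal F\setminus\{X\}},\qquad T_{X,\mathcal F}=U_X-U_XG_{\mathcal F}U_X .$$

Iterating produces a finite sum over sequences of distinct clusters:

$$G_{\mathbb T}-\tilde G=\sum_{j\ge1}(-1)^j\sum_{X_1,\dots,X_j}\tilde GT_1\tilde GT_2\cdots T_j\tilde G . \tag{13}$$

The factor $T_i$ is supported on $X_i$ and does not depend on $U$ in $X_1,\dots,X_{i-1}$.

Take $\operatorname{Im}z\ne0$, with $z$ as in Lemma 3. Averaging $\|T_i\|^s$ over $\zeta'$ on $X_i$ gives at most $CW^{-2}$, by (A1) and Hölder's inequality. We can therefore average the $s$th power of each term of (13) over $X_1,X_2,\dots$ in that order, and bound each $\tilde G$ by (10).

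Now choose one rare cube in each cluster. Cubes in distinct clusters are disjoint, so $j$ prescribed ones are all rare with probability $n^j$. Since clusters have bounded size, we obtain

$$\mathbb E\,1_{\mathcal A}|(G_{\mathbb T}-\tilde G)(0,x)|^s\le\sum_{j\ge1}(CW^{-2}n)^j\,(g^s)^{*(j+1)}(x). \tag{14}$$

For small $c$,

$$\sum_xg(x)^se^{c\lambda|x|}\le CL^{5\gamma}\lambda^{-(3-2s)}\le CL^{7\gamma}/\lambda .$$

The series (14) thus has ratio $CW^{-2}L^{7\gamma}n/\lambda$ in this weighted norm. Our choice of parameters gives

$$W^{-2}L^{14\gamma}\,n/\Delta\le e^{-(0.5-0.14-o(1))\varepsilon/W^2}\to0 .$$

Therefore, uniformly for $\lambda\ge\Delta$,

$$\sum_xe^{c\lambda|x|}\,\mathbb E\,1_{\mathcal A}|(G_{\mathbb T}-\tilde G)(0,x)|^s=o(1/\lambda). \tag{15}$$

Let $\ell=\lceil A\lambda^{-1}\log L\rceil$ with $A$ a large constant, so that $\ell\ll L$. For $|x|\ge\ell$, (10) and (15) give $\mathbb E1_{\mathcal A}|G_{\mathbb T}(0,x)|^s\le L^{-200}$. On $\mathcal A^c$ use Cauchy–Schwarz and (A1). The result is

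$$\mathbb E|G_{\mathbb T}(0,x)|^{1/4}\le L^{-48}\qquad(|x|\ge\ell). \tag{16}$$

### B. Localization in infinite volume

We use the resampling form of the finite-volume criterion [17,18]. Working on a torus avoids topological surface states.

Let $\Lambda=\{|x|\le\ell+1\}$. Couple the potentials on $\mathbb T$ and $\mathbb Z^3$ so that they agree on $\Lambda$ and are otherwise independent. With $1_\ell$ the indicator of $\{|x|\le\ell\}$,

$$G(0,x)=1_\ell(x)\,G_{\mathbb T}(0,x)+\big(G_{\mathbb T}[D,1_\ell]G\big)(0,x). \tag{17}$$

The commutator involves only sites of norm $\ell$ or $\ell+1$.

Take $x\notin\Lambda$. Let $\hat V$ be $V$ independently resampled on $\Lambda$, and let $\hat\psi=\hat G(\cdot,x)$ be the corresponding Green function. Then

$$G(\cdot,x)=\hat\psi+G(\hat V-V)\hat\psi,\qquad \hat V\hat\psi=-(D_m-z)\hat\psi\ \text{ on }\Lambda .$$

Hence, for $w\in\Lambda$,

$$|G(w,x)|\le C\Big(1+\sum_{v\in\Lambda}|G(w,v)|\,(1+|V(v)|)\Big)\sum_{|v|\le\ell+2}|\hat\psi(v)| .$$

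Insert this into (17), raise to the power $1/8$, and average at fixed $\hat V$. The factor $G_{\mathbb T}$ is independent of $\hat V$, and (A1) applies to $G(w,v)$. Hölder's inequality with exponents $2,4,4$, together with (16), gives

$$\mathbb E|G(0,x)|^{1/8}\le CW^{-1}\ell^8L^{-24}\max_{|v|\le\ell+2}\mathbb E|G(v,x)|^{1/8}.$$

The prefactor is below $1/L$. Iterating, and ending with (A1), yields

$$\mathbb E|G(0,x;z)|^{1/8}\le CW^{-1/8}L^{-\lfloor|x|/(\ell+2)\rfloor}.$$

Take $\lambda=|m-m_c|\ge\Delta$ and nonreal $|z|\le c\lambda$. The deterministic Combes–Thomas bound covers $|\operatorname{Im}z|\ge c\lambda/2$. After decreasing $c$, we obtain for $|E|\le c\lambda$ and all $y\neq0$

$$\mathbb E|G(0,x;E+iy)|^{1/8}\le\min\big(CW^{-1/8},\ L^2e^{-c\lambda|x|}\big).$$

This proves (i) for $|m|\le2\eta$.

For $2\eta\le|m|\le|m_2|$ the clean operator has a fixed gap, and we follow Ref. [8]. Apply (13) with background $(D_m-z)^{-1}$, with single sites as clusters, and with $U=V$ restricted to a finite box. By (A1), $\mathbb E\|T_i\|^{1/2}\le CW^{1/2}$, so the series converges for small $W$. Letting the box grow gives

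$$\mathbb E|G(0,x;E+iy)|^{1/2}\le Ce^{-c|x|}\qquad(|E|\le c), \tag{18}$$

uniformly in $y\neq0$ and $0\le W\le W_0$. This completes (i).

### C. Lower bound on the localization length

Take $z=i\Delta$ and $\lambda=|m-m_c|+\Delta$. Since $\xi\ge1$, we may assume $\lambda\le e^{-\varepsilon/W^2}$.

On $\mathcal A$, (9) shows that $(D_m+\tilde V-z)\Phi_a=O(\lambda)$ at every site, while the spatial average of $|\Phi_a|$ is at least $\frac12$. Translation invariance then gives

$$\sum_x\mathbb E\,1_{\mathcal A}|\tilde G(0,x)|\ge c/\lambda .$$

Put $r=L^{-6\gamma}/\lambda\ge1$. By (10), the sites with $|x|\le r$ or $|x|\ge\ell$ contribute $o(1/\lambda)$. Since $|\tilde G|\le C$, we also have $|\tilde G|^s\ge c|\tilde G|$. By (15), there is therefore a site with $r<|x|<\ell$ at which

$$\mathbb E|G_{\mathbb T}(0,x)|^s\ge c\ell^{-3}\ge L^{-2}.$$

Both $G_{\mathbb T}$ and $G$ are bounded by $1/\Delta\le L$. Thus $\mathbb E|G_{\mathbb T}(0,x)|^{1/8}\ge L^{-3}$, while by (16) the last term of (17) has $1/8$-moment at most $L^{-20}$. It follows that $\mathbb E|G(0,x;i\Delta)|^{1/8}\ge L^{-4}$.

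The definition of $\xi$ now gives

$$\xi\ge\frac r{5\log L}\ge\frac{e^{-\varepsilon/W^2}}\lambda,$$

which is (ii).

### D. The two insulators are distinct

Appendix B shows that $\nu$ is constant along any path in $(m,W)$ on which the fractional moments at $z=iy$ decay exponentially, with locally uniform constants.

By (i), each side of the window connects in this way to $m=\pm|m_2|$. By (18), we can then turn off the disorder. The clean indices differ, because the band mass changes sign at an odd number of time-reversal invariant momenta.

If $\xi$ were bounded on $[m_c-\Delta,m_c+\Delta]$, the two sides would have the same index. By compactness, $\mathcal M_W$ is therefore nonempty. Part (i) confines it to the window. This proves (iii) and completes the proof of the theorem. ∎

## V. Discussion and Conclusion

The theorem determines the weak-disorder phase diagram at the band center, apart from a window no wider than the rare-region weight $e^{-S/W^2}$, up to subexponential factors. The bound can be made fully explicit. The self-consistent Born approximation for the critical band structure places the semimetal-to-metal transition at $W_{\rm B}=I^{-1/2}$. Equations (1) and (2) therefore imply

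$$\operatorname{diam}\mathcal M_W\le\exp\!\Big[-\frac{W_{\rm B}^2-o(1)}{2W^2}\Big].$$

The full exponent $S$ has a simple interpretation. A volume of side $1/\lambda$ contains about $n/\lambda^3$ rare regions, so requiring it to contain none would give only $S/3$. Each region, however, couples to the rest of that volume through a tail of amplitude $\lambda^2$. The relevant parameter is thus $n/\lambda$, and the expansion (14) reaches this threshold as $s\to1$.

For simulations, Eq. (3) means that the transition scales like a direct Dirac transition, on the logarithmic scale, for all lengths $e^{a/W^2}$ with $a<S$. Resolving a metallic interval requires tuning the mass with the accuracy (2). For doped samples with weak short-ranged disorder, the sliver proposed in Ref. [7] is narrower than every power of $W$.

These statements are asymptotic. We have not estimated $W_0$, so they cannot be compared directly with the data at $W\approx0.6t$ in Ref. [7]. They also leave open whether $\mathcal M_W$ contains an interval, and hence whether (2) is attained. At $\lambda\sim n$ our expansion has no small parameter, and establishing a metal there will require a different method.

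## Appendix A: Standard estimates

*Fractional moments.* For a dissipative $N\times N$ matrix $M$, the set $\{v\in\mathbb R:\|(M+v)^{-1}\|>r\}$ has measure at most $CN/r$ (Ref. [18], Lemma 3.1).

Suppose that the potential on a finite set $X$ consists of independent Gaussians of standard deviation $\tau$, with arbitrary means. By the Schur complement formula, $1_XG1_X=(V_X+M)^{-1}$, where $M$ or $-M$ is dissipative and independent of $V_X$. Averaging over the constant component of $V_X$ gives

$$\mathbb E_X\|1_XG(z)1_X\|^{\sigma}\le C_{\sigma,|X|}\,\tau^{-\sigma}\qquad(0<\sigma<1). \tag{A1}$$

This is uniform in nonreal $z$ and in the potential outside $X$.

*Clean kernels.* Let $d(k)$ be the distance to the nodes, and $\lambda=|\mu|+|y|$. The symbol of $(D_\mu-iy)^{-1}$ satisfies

$$|\partial_k^\alpha(D_\mu(k)-iy)^{-1}|\le C_\alpha(\lambda+d(k))^{-1-|\alpha|}.$$

Decompose it into dyadic shells and integrate by parts. A shell at scale $\kappa\gtrsim\lambda$ contributes at most $C_N\kappa^2(1+\kappa|x|)^{-N}$. Summing over shells gives (4), and also

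$$|\Pi_a(D_\mu-iy)^{-1}(x)|\le C(R+|x|)^{-2}(1+\lambda|x|)^{-10}\qquad(\lambda\le4\eta).$$

For $\lambda\ge1/L$, periodization preserves (4) and the bound $C(R+|x|)^{-2}$.

The $\ell^q$ and $\ell^\infty$ estimates in (8) follow from the HLS and Hölder inequalities, respectively. The two $\ell^p$ estimates follow from the Mikhlin multiplier theorem and transference to $\mathbb T$ [19]. The theorem applies because multiplying the symbol by $\lambda\Pi_a$ or by $(e^{i(k-k_a)_j}-1)\Pi_a$ gives uniform order-zero symbol bounds about $k_a$.

## Appendix B: The $\mathbb Z_2$ index

We use the noncommutative index of Refs. [20,21], and include the continuity argument that we need.

Let $P=1_{H<0}$. By (A1) or the clean gap, zero is almost surely not an eigenvalue. Thus $P(0,x)=-(2\pi)^{-1}\int G(0,x;iy)\,dy$ for $x\ne0$.

For $|y|\le1$, use $|G|\le|y|^{-7/8}|G|^{1/8}$. For $|y|\ge1$, use the off-diagonal Combes–Thomas bound $Cy^{-2}e^{-c|x|}$. Exponential decay of fractional moments then implies exponential decay of $\mathbb E|P(0,x)|$ [13].

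Add an auxiliary spin $\boldsymbol\sigma'$. Let $F(x)=\boldsymbol\sigma'\cdot\hat{\mathbf n}(x)$, where $\hat{\mathbf n}(x)$ is the Euclidean unit vector from $(\frac12,\frac12,\frac12)$ to $x$. Then $|F(x+v)-F(x)|\le C|v|/\langle x\rangle$.

Decomposing a translation-covariant operator $M$ into its diagonals bounds the Schatten 4-norm of its commutator with $F$:

$$\big(\mathbb E\|[M,F]\|_4^4\big)^{1/4}\le C\sum_v|v|\,\big(\mathbb E|M(0,v)|^4\big)^{1/4}. \tag{B1}$$

So $[P,F]$ is almost surely compact. Define

$$\nu=\dim\ker\big(PFP|_{\operatorname{Ran}P}\big)\bmod2 .$$

Time reversal, acting on both the physical and auxiliary spins, squares to $+1$. It commutes with $P$ and anticommutes with $F$. Hence $iPFP$ is a real skew-adjoint Fredholm operator on $\operatorname{Ran}P$, and $\nu$ is invariant under compact perturbations within this class [22]. A translation changes $F$ by a compact operator, so ergodicity makes $\nu$ almost surely constant.

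The nonzero eigenvalues of

$$(PFP)^2=P-PF(1-P)FP$$

have even multiplicity. The positive eigenvalues of $i[P,F]$ are the nonzero singular values of $(1-P)FP$. Thus, for any $b\in(0,1)$, $\nu$ is the parity of the number of eigenvalues of $i[P,F]$ in $(b,1]$. In particular, $\nu$ is locally constant as a function of $[P,F]$ in norm.

Realize all disorder strengths as multiples of one standard Gaussian field. If $(m_j,W_j)\to(m,W)$, strong resolvent convergence gives $P_j\to P$ strongly, almost surely. With locally uniform exponential decay, dominated convergence in (B1) gives $\|[P_j-P,F]\|\to0$ in probability. Hence $\nu_j=\nu$ for large $j$, as required in Sec. IV D.

Finally, take $W=0$ and $m\neq0$. In an eigenbasis of $\Gamma$, the operator $1-2P$ is off-diagonal, with unitary blocks $u$ and $u^*$. Put $F_+=(1+F)/2$.

Since $[F_+,1-2P]=[P,F]$, the eigenvalue count above shows that $\nu$ is the parity of $\dim\ker F_+(1-2P)F_+$ on $\operatorname{Ran}F_+$. This is the parity of the Fredholm index of $F_+uF_+$. By the odd index theorem [23], that index equals the three-dimensional winding number of $u$, up to sign.

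The winding number is, up to sign, the degree of the normalized vector of coefficients of $(\alpha_1,\alpha_2,\alpha_3,\beta)$ in $D_m(k)$. Counting preimages of $(0,0,0,-1)$ shows that $\nu$ is the parity of the number of $k\in\{0,\pi\}^3$ at which the coefficient of $\beta$ is negative. This is the Fu–Kane strong index [24]. It changes at $m=0$, because there are one or three nodes.

## References

1. C. W. Groth et al., Phys. Rev. Lett. **103**, 196805 (2009).
2. P. Goswami and S. Chakravarty, Phys. Rev. Lett. **107**, 196803 (2011).
3. K. Kobayashi, T. Ohtsuki and K.-I. Imura, Phys. Rev. Lett. **110**, 236803 (2013).
4. R. Nandkishore, D. A. Huse and S. L. Sondhi, Phys. Rev. B **89**, 245110 (2014).
5. J. H. Wilson, arXiv:2609.30372.
6. P. W. Brouwer, M. S. Foster, J. H. Pixley, L. Radzihovsky, B. Roy and J. H. Wilson, arXiv:2612.27341.
7. Y. Fu, J. H. Wilson, D. A. Huse and J. H. Pixley, arXiv:2309.09857.
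8. M. Aizenman, Rev. Math. Phys. **6**, 1163 (1994).
9. A. Elgart, Duke Math. J. **146**, 331 (2009).
10. G. Bal, arXiv:2610.38150.
11. F. Germinet, A. Klein and J. H. Schenker, Ann. Math. **166**, 215 (2007); G. Panati, C. Rojas-Molina and V. Rossi, arXiv:2604.27194.
12. OpenAI, *Absolutely Continuous Spectrum for Weak-Disorder Anderson Models in Dimensions at Least Three*, preprint (2026).
13. M. Aizenman and G. M. Graf, J. Phys. A **31**, 6783 (1998).
14. A. Gloria and F. Otto, Ann. Probab. **39**, 779 (2011). For a related splitting of scales, see S. Armstrong, A. Hannukainen, T. Kuusi and J.-C. Mourrat, ESAIM: M2AN **55**, 37 (2021).
15. M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).
16. S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities* (Oxford, 2013).
17. M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).
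18. M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker and G. Stolz, Invent. Math. **163**, 343 (2006).
19. L. Grafakos, *Classical Fourier Analysis*, 3rd ed. (Springer, 2014).
20. J. Grossmann and H. Schulz-Baldes, Commun. Math. Phys. **343**, 477 (2016).
21. H. Katsura and T. Koma, arXiv:1611.01928.
22. M. F. Atiyah and I. M. Singer, Publ. Math. IHÉS **37**, 5 (1969).
23. E. Prodan and H. Schulz-Baldes, J. Funct. Anal. **271**, 1150 (2016).
24. L. Fu and C. L. Kane, Phys. Rev. B **76**, 045302 (2007).
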